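\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\mc}{\mathcal}
\renewcommand{\d}{\,\mathrm{d}}
\newtheorem{teo}{Theorem}[section]
\newtheorem{defin}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}

\begin{document}

\title[Exponential Fermi acceleration in a quantum box]{On the Schr\"odinger equation in a box with a moving wall: revivals, resonant beams and exponential Fermi acceleration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a quantum particle in a planar box can be accelerated exponentially fast by a smooth, periodic and arbitrarily small motion of one wall. The energy grows exponentially for an open and dense set of initial data, and the absolutely continuous spectrum of the Floquet operator is the whole unit circle. The result extends to every higher dimension, while both phenomena are known to be impossible in dimension one.
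\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

In this paper we study the Schr\"odinger equation in a bounded domain whose boundary oscillates periodically. This is the quantum version of Ulam's model of Fermi acceleration \cite{Ulam}, and the question is how much energy the wall can transfer to the particle. The growth is at most exponential. The problem we address is whether a smooth periodic motion can actually produce exponential growth.

In dimension one it cannot. A change of variables leads to an equation with a bounded potential, smooth in time, and with increasing spectral gaps. The energy is then $O(t^\epsilon)$ for every $\epsilon>0$ by a theorem of Nenciu \cite{Nenciu}, and the Floquet operator has no absolutely continuous spectrum by a theorem of Howland \cite{Howland}. Resonant acceleration was found by \v Seba \cite{Seba} for walls whose velocity jumps. Bourgain \cite{Bourgain} proved the bound $O(t^\epsilon)$ for smooth potentials on tori of any dimension. Exponential growth is known for quadratic Hamiltonians on the whole space, see e.g.\ \cite{LZZ}.

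For billiards in higher dimension, exponential acceleration has been expected for some time. In the classical case it was predicted in \cite{STR,GRT}, and it was proved by Zhou \cite{Zhou} for a rectangle with moving slits. In the quantum case the closest work is that of Turaev \cite{Turaev}, who proposed a mechanism based on a slow permutation of the energy levels. It applies the adiabatic approximation to all the levels visited, which for a fixed motion is not justified uniformly in the energy. Duca, Joly and Turaev \cite{DJT1,DJT2} obtained rigorous permutation and controllability results of this kind. These hold on finite time intervals, with a motion that depends on the required accuracy. To our knowledge, no fixed smooth periodic motion producing exponential growth was known.

Our main result, Theorem~\ref{teo:main}, provides such a motion. It starts from an arbitrary rectangle, moves only one side, and is as small as we wish in any given $C^r$ norm.

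For well-posedness we use the method of diffeomorphisms, as in the treatment of the wave equation on moving domains by Lazzaroni, Molinarolo, Riva and Solombrino \cite{LMRS}. They transfer the problem to a fixed domain by time-dependent diffeomorphisms, and they express the exchange of energy by a density on the boundary, quadratic in the normal derivative. For regular solutions of the Schr\"odinger equation the corresponding balance is
\[
\frac{\mathrm d}{\mathrm dt}\int_{\Omega_t}|\nabla\psi|^2=-\int_{\partial\Omega_t}\omega\,|\partial_\nu\psi|^2\d\mc H^1,
\]
where $\omega$ is the outward normal velocity. This formula helps to interpret the construction. To gain energy, the density $|\partial_\nu\psi|^2$ must be larger while the wall advances than while it recedes. Moreover, at frequency $n$ the density has size $n^2$. Hence a bump of height $1/n$ exerts a force of size $n$, enough to change the direction of the particle in unit time. Bumps adapted to the frequencies $\Lambda^k$, with $\Lambda>1$, are exponentially small, so infinitely many of them fit on one smooth wall. The difficulty is to make the particle meet, during the $k$-th period, only the bump designed for it.

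In Section~\ref{sec:setting} we state the result. In Section~\ref{sec:square} we reduce the problem to an almost fixed square. We also show that suitably timed motions of a flat wall change the shape of the box and return every high-frequency state to its initial form. In Section~\ref{sec:beams} we construct beams along a periodic ray, whose direction is locked to the shape of the box by a small tilt of the wall. In Section~\ref{sec:transport} we modulate the curvature of the wall in order to steer the envelope of a wave packet. In Section~\ref{sec:fermi} we combine two rays with different slopes into a cycle that multiplies the momentum by $\Lambda$.

Several ingredients are classical. The change of variables \eqref{eq:lens} appears in \cite{BK84}, revivals are the Talbot effect \cite{BK96}, and for Gaussian beams we refer to \cite{Ralston}. Locking to a resonance is familiar in classical mechanics \cite{Neishtadt}. Prescribing the width of a Gaussian and deducing the potential is the method of \cite{LR,Chen}. Sums of small perturbations, each tuned to one frequency, occur in many counterexamples, for instance in \cite{CDS}.

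\subsection*{Notation}
A dot denotes the time derivative. We set $Q:=(0,\pi)^2$, and $\|\cdot\|$ is the norm of $L^2(Q)$. The index $k$ is a large integer, and the constants $c,C>0$ do not depend on it. We write $A\asymp B$ if $cB\le A\le CB$. A family of smooth functions, indexed by $k$ and possibly by a further parameter, is \emph{tame} if each derivative is bounded by $k^C$ on each bounded set. Here $C$ depends only on the set and on the order of the derivative. The symbol $O_*(\epsilon)$ stands for $\epsilon$ times a tame family. Finally,
\[
\gamma_\sigma(z):=(\pi\sigma^2)^{-1/4}e^{-z^2/(2\sigma^2)},\qquad X_k:=1+\frac1k,\qquad \delta_k:=\frac1{20k^2}.
\]
The intervals $[X_k-4\delta_k,X_k+4\delta_k]\subset(0,\pi)$ are pairwise disjoint.

\section{The Schr\"odinger equation on moving domains}\label{sec:setting}

Let $f\in C^\infty(\R^2)$ be positive and $T$-periodic in its first variable, and set
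\[
\Omega_t:=\{(x,Y):\ 0<x<\pi,\ 0<Y<f(t,x)\}.
\]
Up to scaling, the horizontal length $\pi$ is no restriction. We consider the problem
\begin{equation}\label{eq:psi}
\begin{cases}
i\dot\psi+\Delta\psi=0&\text{in }\Omega_t,\\
\psi=0&\text{on }\partial\Omega_t,\\
\psi(0)=\psi_0,
\end{cases}
\end{equation}
and the energy $\mc E(t):=\|\nabla\psi(t)\|^2_{L^2(\Omega_t)}$. Well-posedness follows from the method of diffeomorphisms; see \cite{DJ} for general domains.

\begin{prop}\label{prop:wp}
Problem \eqref{eq:psi} has a unitary propagator $U(t,s)\colon L^2(\Omega_s)\to L^2(\Omega_t)$, with $U(t+T,s+T)=U(t,s)$. It maps $H^1_0(\Omega_s)$ to $H^1_0(\Omega_t)$ with norm at most $Ce^{C|t-s|}$. If $\tilde\psi$ is smooth up to the boundary and vanishes on $\partial\Omega_t$, then
\begin{equation}\label{eq:duhamel}
\|U(t_+,t_-)\tilde\psi(t_-)-\tilde\psi(t_+)\|_{L^2(\Omega_{t_+})}\le\int_{t_-}^{t_+}\|(i\partial_t+\Delta)\tilde\psi\|_{L^2(\Omega_t)}\d t.
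\end{equation}
\end{prop}

\begin{proof}
The map $\Phi(t,x,y):=(x,f(t,x)y/\pi)$ sends $Q$ onto $\Omega_t$, and $\psi\mapsto u:=(f/\pi)^{1/2}\psi\circ\Phi$ is unitary. The equation becomes $i\dot u=H(t)u$, where $H(t)$ is defined by the Hermitian form
\[
\|\nabla\psi\|^2_{L^2(\Omega_t)}+\big\langle i(\dot f/f)(y\partial_y+\tfrac12)u,u\big\rangle_{L^2(Q)},\qquad u\in H^1_0(Q).
\]
This form is smooth in $t$, and it is bounded and coercive on $H^1_0(Q)$ after adding a constant. By Kisy\'nski's theorem \cite{Kis}, such a family generates a unique unitary propagator, which is strongly continuous on the form domain. The bound in $H^1_0$ follows from the uniform boundedness principle and periodicity. Inequality \eqref{eq:duhamel} follows from Duhamel's formula.
\end{proof}

We denote by $U:=U(T,0)$ the Floquet operator.

\begin{teo}\label{teo:main}
Let $b_0>0$, $r\in\N$ and $\varepsilon>0$. There exist $T,\lambda>0$, a positive function $f\in C^\infty(\R^2)$, $T$-periodic in time, with
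\[
f(0,\cdot)\equiv\pi b_0,\qquad \|f-\pi b_0\|_{C^r(\R^2)}\le\varepsilon,
\]
and a vector $\psi_*\in L^2(\Omega_0)$ with the following properties.
\begin{itemize}
\item[(i)] The vectors $U^l\psi_*$, $l\in\Z$, are orthonormal. Hence $U$ acts as a bilateral shift on their closed span $\mc H_*$, and its absolutely continuous spectrum is the whole unit circle.
\item[(ii)] For every $\psi_0\in H^1_0(\Omega_0)$ which is not orthogonal to $\mc H_*$ in $L^2(\Omega_0)$, there is $c>0$ such that
\[
\mc E(t)\ge c\,e^{\lambda t}\qquad\text{for every }t\ge0.
\]
\end{itemize}
\end{teo}

\begin{rem}
The exceptional data in (ii) lie in a closed subspace of $L^2(\Omega_0)$ of infinite codimension. Thus exponential growth occurs on an open and dense subset of $H^1_0(\Omega_0)$, and also of $C^\infty_c(\Omega_0)$. By Proposition~\ref{prop:wp}, no faster type of growth is possible.
\end{rem}

\begin{rem}
The theorem extends to $\Omega_t\times\Sigma$ for every bounded open set $\Sigma\subset\R^{N-2}$. It suffices to multiply $\psi_*$, and the packets $g_k$ of Section~\ref{sec:fermi}, by a Dirichlet eigenfunction of $\Sigma$. Our function $f$ is also even and $2\pi$-periodic in $x$. By odd reflection we therefore obtain exponentially growing solutions in the channel $\{0<Y<f(t,x)\}$ over $\R/2\pi\Z$, whose boundary is smooth.
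\end{rem}

\section{Reformulation on the square and revivals}\label{sec:square}

We look for $f$ in the form
\[
f(t,x)=b(t)\big(\pi+h(t,x)\big),
\]
where $b>0$, and $h$ is smooth, even and $2\pi$-periodic in $x$, with $|h|\le1/2$. We remove $b$ by the unitary change of variables
\begin{equation}\label{eq:lens}
\psi(t,x,Y)=b^{-1/2}e^{i\dot bY^2/(4b)}\phi(t,x,Y/b).
\end{equation}
A direct computation turns \eqref{eq:psi} into the Dirichlet problem on $\{0<x<\pi,\ 0<y<\pi+h\}$ for
\begin{equation}\label{eq:L}
L\phi:=i\dot\phi+\partial_x^2\phi+\beta(t)\partial_y^2\phi-v(t)y^2\phi=0,\qquad \beta:=b^{-2},\quad v:=b\ddot b/4.
\end{equation}

\begin{defin}
A \emph{stage} is an interval $[t_-,t_+]$ such that $\beta$ is constant near each endpoint, $\beta(t_-)\ne\beta(t_+)$ and $h(t_\pm,\cdot)=0$. It is a \emph{revival stage} if
\[
h\equiv0,\qquad t_+-t_-\in2\pi\Z,\qquad \int_{t_-}^{t_+}\beta\d t\in2\pi\Z.
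\]
It is a \emph{resonant stage of slope $q$}, where $q$ is a positive even integer, if
\begin{equation}\label{eq:res}
\int_{t_-}^{t_+}\frac{\beta}{1+q^2\beta}\d t\in2\pi\Z.
\end{equation}
We denote by $V$ the propagator of \eqref{eq:L} across a stage. It is unitary on $L^2(Q)$.
\end{defin}

Approximate solutions will be built by reflection. We set
\[
\mc SG(x,y):=G(x,y)-G(x,-y)-G(-x,y)+G(-x,-y).
\]
Suppose that $G$ is smooth on $[t_-,t_+]\times\R\times[-4,4]$, is $2\pi$-periodic in $x$, and satisfies
\begin{equation}\label{eq:bc}
G(t,x,\pi+h(t,x))=G(t,x,-\pi-h(t,x))\qquad\text{for all }t,x.
\end{equation}
Then $\mc SG$ vanishes on the whole boundary. Since $\mc S$ commutes with $L$, inequality \eqref{eq:duhamel} gives
\begin{equation}\label{eq:approx}
\|V\mc SG(t_-)-\mc SG(t_+)\|\le2\int_{t_-}^{t_+}\|LG(t)\|_{L^2((-\pi,\pi)\times(-4,4))}\d t.
\end{equation}

\subsection{Wave packets}
Fix $\Lambda>1$, a positive even integer $q_1$, and $q_2:=q_1+2$. Consider the function
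\[
p(x,y):=e^{i(mx+ny)}\,\gamma_{\sigma_1}(x-q_1y-Z_1)\,\gamma_{\sigma_2}(x-q_2y-Z_2)
\]
with real parameters. The \emph{packet} with momentum $(m,n)$, centres $(Z_1,Z_2)$ and widths $(\sigma_1,\sigma_2)$ is
\[
g:=\mc S\Big(\sum_{l\in\Z^2}p(\cdot+2\pi l)\Big)\in L^2(Q).
\]
A sequence of packets $g_k$ is \emph{admissible} if $m_k\asymp\Lambda^k$, $n_k\asymp\Lambda^k$, and $k^4\sigma_{i,k}\to1$ for $i=1,2$.

For $(m,n)\in\Z^2$ let $e_{mn}:=\mc S(e^{i(mx+ny)})=-4\sin(mx)\sin(ny)$.

\begin{lemma}\label{lem:packet}
Let $g_k$ be admissible. Then
\[
g_k=\sum_{|(m,n)-(m_k,n_k)|\le k^5}c^k_{mn}e_{mn}+r_k,\qquad |c^k_{mn}|\le C,\qquad\|r_k\|\le Ce^{-ck^2}.
\]
Moreover, $\|g_k\|^2\to1/2$ and $\|g_k\|_{H^{-1}(Q)}\le C\Lambda^{-k}$.
\end{lemma}

\begin{proof}
By Poisson summation, the Fourier coefficients of the periodization of $p$ are $c^k_{mn}=(2\pi)^{-2}\hat p(m,n)$. They are bounded by $C\exp(-ck^{-8}|(m,n)-(m_k,n_k)|^2)$, which gives the expansion. For large $k$ the retained indices lie in the open first quadrant. There the $e_{mn}$ are orthogonal Dirichlet eigenfunctions of norm $2\pi$, with eigenvalues $\asymp\Lambda^{2k}$. Hence, up to $o(1)$, $\|g_k\|^2$ is the squared norm of the periodization on the torus. The translates of $p$ are asymptotically disjoint, so this tends to $\|p\|^2_{L^2(\R^2)}=1/|q_2-q_1|=1/2$. The bound in $H^{-1}$ follows from the size of the eigenvalues.
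\end{proof}

\subsection{Revivals}
\begin{prop}\label{prop:revival}
For a revival stage there is $\vartheta\in\R$ such that every admissible sequence satisfies
\[
\|Vg_k-e^{i\vartheta}g_k\|\le Ck^{10}\Lambda^{-k}.
\]
\end{prop}

\begin{proof}
For $(m,n)\in\Z^2$ with $n\ge1$, define
\[
G:=\exp\Big(i(mx+ny)-i\int_{t_-}^t\big(m^2+\beta n^2+\tfrac{\pi^2}3v\big)\Big)\Big(1+\frac{v\,(y^3-\pi^2y)}{6i\beta n}\Big).
\]
This function satisfies \eqref{eq:bc}. In $LG$ the terms of order $n^0$ cancel, so $|LG|\le C/n$ uniformly in $m$. Since $v(t_\pm)=0$, estimate \eqref{eq:approx} and the definition of revival stage give
\[
\|Ve_{mn}-e^{i\vartheta}e_{mn}\|\le C/n,\qquad\vartheta:=-\frac{\pi^2}3\int_{t_-}^{t_+}v\d t.
\]
We sum over the $O(k^{10})$ terms in Lemma~\ref{lem:packet}.
\end{proof}

\section{Beams along a periodic ray}\label{sec:beams}

In this section and the next we fix $\beta$ on a resonant stage of slope $q$. We set
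\[
M:=1+q^2\beta,\qquad \mu:=\frac{q\beta}M,\qquad \kappa:=\frac{M\dot\mu}{2\beta},
\]
\[
c_0:=\frac{\pi^2}3(M\kappa^2+v),\qquad c_2:=3\beta\kappa^2-\frac q2\ddot\mu-Mq^2\dot\mu^2.
\]
The functions $\kappa,c_0,c_2$ vanish near $t_\pm$. Given $J\in\N$, we put $m(t):=\mu J$ and $n(t):=J/M$. Then
\begin{equation}\label{eq:mn}
n+qm=J,\qquad m=q\beta n,\qquad m^2+\beta n^2=J^2\beta/M,\qquad\dot m=2\beta n\kappa.
\end{equation}
The second identity says that the group velocity $(2m,2\beta n)$ is parallel to the closed line of direction $(q,1)$ on the torus.

Given a bounded sequence $\alpha=\alpha_k$, we use the transversal variables
\[
z:=x-qy-X_k,\qquad s:=z+\alpha.
\]
For a function $G$ with bounded support in $x$, we write $\mc PG:=\sum_{l\in\Z}G(\cdot+2\pi l,\cdot)$. The next lemma reduces the evolution of a beam to a one-dimensional equation, whose potential $W$ is determined by the shape of the wall.

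\begin{lemma}\label{lem:beam}
Let $J\asymp\Lambda^k$ be an integer. Let $W(t,z)$ be real and tame, and let $a(t,z)$ be tame and supported in $|z|\le\delta_k$. Assume that:
\begin{itemize}
\item[(a)] for $|z|\le2\delta_k$ one has
\[
h(t,X_k+z)=\frac{\pi\kappa s}n+\frac{h_2}{n^2},\qquad h_2:=\frac\pi{2\beta}\big(c_0+c_2s^2-W\big);
\]
\item[(b)] if $x\in\R$ and $|x-X_k|\ge\frac32\delta_k$, then $|x\pm qh(t,x)-X_k|>\delta_k$.
\end{itemize}
Then the functions $F^\pm:=\mc S\mc P\big(e^{iJy+i\mu(t_\pm)Js}\,a(t_\pm,z)\big)$ satisfy
\[
\|VF^--F^+\|\le C\int_{t_-}^{t_+}\|i\dot a+M\partial_z^2a-Wa\|_{L^2(\R)}\d t+k^C\Lambda^{-k}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the phase.} Let
\[
\Theta:=Jy+ms-\kappa sy-J^2\int_{t_-}^t\frac\beta M.
\]
In the variables $(x,y)$ we have $\partial_x\Theta=m-\kappa y$ and $\partial_y\Theta=n-\kappa(s-qy)$. We now use $(t,s,y)$ as coordinates, so that $\partial_x$ becomes $\partial_s$ and $\partial_y$ becomes $\partial_y-q\partial_s$. By \eqref{eq:mn},
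\begin{equation}\label{eq:conj}
e^{-i\Theta}L(e^{i\Theta}B)=2i\beta n\,\partial_yB+\mc MB,
\end{equation}
where
\[
\mc M:=i\partial_t+(\partial_s-i\kappa y)^2+\beta\big(\partial_y-q\partial_s-i\kappa(s-qy)\big)^2+\dot\kappa sy-vy^2.
\]
Indeed, the terms of order $J^2$ cancel. The terms of order $J$ add up to $2i\beta n\partial_y+(2\beta n\kappa-\dot m)s$, and the last coefficient vanishes.

\emph{Step 2: the amplitude.} If $A$ does not depend on $y$, the mean of $\mc MA$ over $y\in(-\pi,\pi)$ is
\[
\overline{\mc M}A=i\dot A+M\partial_s^2A+2i\beta q\kappa(s\partial_sA+A)-(\beta\kappa^2s^2+c_0)A.
\]
We also introduce the operator
\[
\mc NA:=2i\beta q\kappa\,s\partial_sA+2\beta\Big(\frac{h_2}\pi-\kappa^2s^2\Big)A,
\]
which will account for the reflection at the wall. Since $2\beta\kappa=M\dot\mu$,
\[
(\overline{\mc M}+\mc N)A=i\dot A+M\partial_s^2A+2iMq\dot\mu\big(s\partial_sA+\tfrac12A\big)-\Big(W+\big(\tfrac q2\ddot\mu+Mq^2\dot\mu^2\big)s^2\Big)A.
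\]
We choose $A:=e^{-iq\dot\mu s^2/2}a$, and obtain
\begin{equation}\label{eq:eff}
(\overline{\mc M}+\mc N)A=e^{-iq\dot\mu s^2/2}\big(i\dot a+M\partial_s^2a-Wa\big).
\end{equation}
Set
\[
B_1:=\frac1{2i\beta}\int_0^y(\overline{\mc M}-\mc M+\mc N)A\d y',\qquad B^0:=A+\frac{B_1}n.
\]
The function $B_1$ is tame and supported in $|z|\le\delta_k$. Its definition and \eqref{eq:conj} give
\begin{gather}
e^{-i\Theta}L(e^{i\Theta}B^0)=(\overline{\mc M}+\mc N)A+O_*(J^{-1}),\label{eq:int}\\
B_1|_{y=\pi}-B_1|_{y=-\pi}=-\frac{i\pi}\beta\mc NA.\label{eq:jump}
\end{gather}

\emph{Step 3: the boundary condition.} For $x\in\R$, consider the points $P_\pm:=(x\pm q\pi,\pm(\pi+h(t,x)))$ and the mismatch
\[
E(t,x):=B^0(P_+)-e^{-i(\Theta(P_+)-\Theta(P_-))}B^0(P_-).
\]
In this step we write $s=x-X_k+\alpha$, so that the transversal coordinate of $P_\pm$ is $s\mp qh$. By (b), $E$ vanishes for $|x-X_k|\ge\frac32\delta_k$. On $|x-X_k|\le2\delta_k$, assumption (a) gives
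\[
\Theta(P_+)-\Theta(P_-)-2\pi J=2\big(nh-\kappa s(\pi+h)\big)=\frac2n\big(h_2-\pi\kappa^2s^2\big)+O_*(J^{-2}).
\]
Since $J$ is an integer, Taylor's formula yields
\[
E=\frac1n\Big(-2\pi q\kappa\,s\partial_sA+2i(h_2-\pi\kappa^2s^2)A+B_1|_{y=\pi}-B_1|_{y=-\pi}\Big)+O_*(J^{-2}).
\]
The first two terms in the bracket add up to $\frac{i\pi}\beta\mc NA$. By \eqref{eq:jump} we conclude that $E=O_*(J^{-2})$.

Let $\eta(y)$ be smooth, equal to $0$ for $y\le0$ and to $1$ for $y\ge2$. Define
\[
G^0:=e^{i\Theta}\big(B^0-\eta(y)E(t,x-q\pi)\big).
\]
Then $G^0(P_+)=G^0(P_-)$ for all $x\in\R$. Since $q$ is even and $h$ is periodic, $G:=\mc PG^0$ satisfies \eqref{eq:bc}. By \eqref{eq:conj}, the correction changes \eqref{eq:int} only by $O_*(J^{-1})$, on a fixed bounded set. Finally, $\kappa(t_\pm)=\dot\mu(t_\pm)=0$ and \eqref{eq:res} give $\|\mc SG(t_\pm)-F^\pm\|\le k^CJ^{-1}$. The claim follows from \eqref{eq:approx}, \eqref{eq:eff} and \eqref{eq:int}.
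\end{proof}

\section{Transport of wave packets}\label{sec:transport}

A packet is a superposition of beams with indices $J=J_k+j$. The tilt of the wall can be adapted only to the central value $J_k$, so the other beams feel a residual force $\dot\mu j$. If this force were left uncontrolled, the packet would be distorted in every period. We first show that a rapidly modulated quadratic potential can reverse its average effect. We write $\mu_\pm:=\mu(t_\pm)$, and note that $\mu_+\ne\mu_-$.

\subsection{Control of the envelope}
\begin{lemma}\label{lem:gauss}
Let $d\ne0$ and $k^4\sigma_k^\pm\to1$. For large $k$ there exist a real tame function $K_k(t)$, a sign $\epsilon_k$ and, for every real $j$ with $|j|\le k^5$, a tame solution $u_j$ of
\begin{equation}\label{eq:osc}
i\dot u_j+M\partial_z^2u_j-(K_kz^2-\dot\mu jz)u_j=0\qquad\text{in }[t_-,t_+]\times\R
\end{equation}
such that:
\begin{itemize}
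\item[(i)] $u_j(t_-)=e^{ij(1/d-\mu_-)z}\gamma_{\sigma_k^-}$;
\item[(ii)] $\|u_j(t_+)-\epsilon_ke^{ij(1/d-\mu_+)z}\gamma_{\sigma_k^+}\|_{L^2(\R)}\le Ck^{-6}$;
\item[(iii)] $\|u_j(t)\|_{L^2(\R)}=1$ and $\|u_j(t)\|_{H^1(\{|z|>\delta_k/2\})}\le Ce^{-k}$ for every $t$.
\end{itemize}
\end{lemma}

\begin{proof}
We omit the index $k$.

\emph{Step 1: explicit solutions.} Let $\rho(t)>0$ be smooth. Define $\theta,\zeta,\Gamma,K$ by
\[
\dot\theta=\frac{2M}{\rho^2},\quad\theta(t_-)=0,\qquad\zeta:=\rho e^{i\theta},\qquad\Gamma:=\frac{\dot\zeta}{2M\zeta}=\frac{\dot\rho}{2M\rho}+\frac i{\rho^2},\qquad K:=-\frac{\dot\Gamma}2-M\Gamma^2.
\]
The imaginary parts in the last expression cancel, so $K$ is real. Define $w,S$ by
\[
\dot w=\dot\mu\zeta,\quad w(t_-)=(1/d-\mu_-)\sigma^-,\qquad\dot S=-Mw^2/\zeta^2,\quad S(t_-)=0.
\]
Substitution shows that
\begin{equation}\label{eq:uj}
u_j:=\pi^{-1/4}\rho^{-1/2}e^{-i\theta/2}\exp\Big(\frac i2\Gamma z^2+ij\frac w\zeta z+ij^2S\Big)
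\end{equation}
solves \eqref{eq:osc}. It satisfies (i) if $\rho(t_-)=\sigma^-$ and $\dot\rho(t_-)=0$.

\emph{Step 2: choice of $\rho$.} For $\tau\ge0$ let
\[
R_\tau(\theta):=e^{\tau(1-\cos\theta)},\qquad\ell(\tau):=\frac{\int_0^{2\pi}R_\tau^3e^{i\theta}\d\theta}{\int_0^{2\pi}R_\tau^2\d\theta}.
\]
The function $\ell$ is real and continuous, with $\ell(0)=0$ and $\ell(\tau)\to-\infty$ as $\tau\to+\infty$. Hence, for large $k$, we can choose $\tau$ in a fixed compact interval so that
\begin{equation}\label{eq:ell}
\ell(\tau)=\frac{(1/d-\mu_+)\sigma^+/\sigma^--(1/d-\mu_-)}{\mu_+-\mu_-}.
\end{equation}
Indeed, the right-hand side tends to $-1$. We write $R=R_\tau$ and $\ell=\ell(\tau)$.

Let $I$ be a final subinterval of the stage on which $\beta$ is constant. Fix a smooth nondecreasing function $\eta_1$, passing from $0$ to $1$ in the interior of $I$. Fix also a nonzero smooth function $\eta_2\ge0$ supported in the interior of $I$. For $\tau'\in[0,1]$ set
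\[
\sigma(t):=\big(\sigma^-+(\sigma^+-\sigma^-)\eta_1(t)\big)\big(1+\tau'\eta_2(t)\big).
\]
We define $\theta$ and $\rho$ by
\[
\int_0^{\theta(t)}R^2=\int_{t_-}^t\frac{2M}{\sigma^2},\qquad\rho:=\sigma R(\theta).
\]
Then $\dot\theta=2M/\rho^2$, as required in Step 1. As $\tau'$ varies, $\int_{t_-}^{t_+}2M/\sigma^2$ sweeps an interval of length at least $ck^8$. We can therefore choose $\tau'$ so that $\theta(t_+)\in2\pi\Z$. Since $R(0)=1$ and $R'(0)=0$, we get
\begin{equation}\label{eq:ends}
\zeta(t_\pm)=\sigma^\pm,\qquad\Gamma(t_\pm)=i/(\sigma^\pm)^2.
\end{equation}
Moreover $\rho\asymp k^{-4}$ and $|w|+|\dot w|\le Ck^{-4}$, and the functions $\zeta^{\pm1},\Gamma,K,w,S$ are tame.

The $L^2$ norm is conserved by \eqref{eq:osc}. Thus \eqref{eq:uj} gives $|u_j|=\gamma_\rho(z-z_j)$, where
\[
z_j=-j\rho^2\operatorname{Im}(w/\zeta)=O(k^{-3}).
\]
Each derivative of $u_j$ is $u_j$ times a polynomial in $z$ with tame coefficients. This proves that $u_j$ is tame. It also proves (iii), because $\delta_k\asymp k^{-2}$.

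\emph{Step 3: averaging.} By the definition of $\ell$, the function $R^2(Re^{i\theta}-\ell)$ has a periodic primitive $D(\theta)$, and
\[
R(\theta)e^{i\theta}-\ell=\frac{\sigma^2}{2M}\frac{\mathrm d}{\mathrm dt}D(\theta).
\]
On the support of $\dot\mu$ we have $\sigma=\sigma^-$. An integration by parts therefore gives
\[
w(t)=w(t_-)+\ell\sigma^-(\mu(t)-\mu_-)+O(k^{-12}).
\]
In particular $\operatorname{Im}w=O(k^{-12})$ throughout the stage. By \eqref{eq:ell} we also have $w(t_+)=(1/d-\mu_+)\sigma^++O(k^{-12})$.

Next, $\dot S=-\frac12\dot\theta\,w^2e^{-2i\theta}$ and $\dot we^{-2i\theta}=\dot{\bar w}$. Hence
\[
4i\dot S=\frac{\mathrm d}{\mathrm dt}\big(w^2e^{-2i\theta}-\bar w^2\big)-2(w-\bar w)\dot{\bar w}.
\]
Since $e^{-2i\theta}=1$ at both endpoints, it follows that $S(t_+)=O(k^{-16})$. Using \eqref{eq:uj}, \eqref{eq:ends} and $|j|\le k^5$, we obtain
\[
u_j(t_+,z)=\epsilon_k\,e^{ij(1/d-\mu_+)z}\gamma_{\sigma^+}(z)\exp\big(O(k^{-3})z+O(k^{-6})\big),
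\]
with $\epsilon_k:=e^{-i\theta(t_+)/2}=\pm1$. Since $\sigma^+\asymp k^{-4}$, this gives (ii).
\end{proof}

\subsection{Construction of the wall}
Let now $\{q,q'\}=\{q_1,q_2\}$. Let $J_k\asymp\Lambda^k$ be real numbers, let $Z_k^\pm$ be bounded sequences, and assume that $k^4\sigma_k^\pm\to1$ and $k^4\sigma_k'\to1$. We denote by $g_k^\pm$ the packet which has
\begin{itemize}
\item momentum $J_k\,(\mu(t_\pm),1/M(t_\pm))$;
\item centre $X_k$ and width $\sigma_k^\pm$ in the variable $x-qy$;
\item centre $Z_k^\pm$ and width $\sigma_k'$ in the variable $x-q'y$.
\end{itemize}
The main point of the following statement is that a single wall works for all large $k$.

\begin{prop}\label{prop:transport}
There is a smooth function $h$, even and $2\pi$-periodic in $x$, vanishing to infinite order at $t_\pm$ and arbitrarily small in a given $C^r$ norm, such that
\[
\|Vg_k^--e^{i\vartheta_k}g_k^+\|\le Ck^{-4}
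\]
for all large $k$ and suitable $\vartheta_k\in\R$.
\end{prop}

\begin{proof}
\emph{Step 1: the wall.} Set
\begin{equation}\label{eq:alpha}
d:=q-q',\qquad\alpha=\alpha_k:=\frac{Z_k^--Z_k^+}{2d(\mu_+-\mu_-)},
\end{equation}
and let $K_k$, $u_j$ be given by Lemma~\ref{lem:gauss}. Since $K_k$ is tame, there are tame cutoffs $\eta_k\in C^\infty_c((t_-,t_+);[0,1])$ such that
\begin{equation}\label{eq:switch}
\int_{t_-}^{t_+}(1-\eta_k)|K_k|\d t\le k^{-10}.
\end{equation}
Fix $\chi\in C^\infty_c((-3,3);[0,1])$ with $\chi=1$ on $[-2,2]$. Writing $s=z+\alpha$, we define
\[
h_k(t,X_k+z):=\chi\Big(\frac z{\delta_k}\Big)\Big[\frac{\pi\kappa Ms}{J_k}+\frac{\pi M^2}{2\beta J_k^2}\big(c_0+c_2s^2-\eta_kK_kz^2\big)\Big].
\]
Each $h_k$ vanishes near $t_\pm$, and $h_k=O_*(\Lambda^{-k})$. Hence $\sum_{k\ge k_0}h_k$ converges in every $C^r$ norm. Let $h$ be the even $2\pi$-periodic extension of this sum from $x\in[0,\pi]$. We choose $k_0$ so large that $h$ has the required smallness, $|h|\le1/2$, and $q|h_k|\le\delta_k/4$ for $k\ge k_0$.

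We check condition (b) of Lemma~\ref{lem:beam}. It is obvious where $h=0$. If $h(t,x)\ne0$, then $x$ is within $3\delta_l$ of a point of $\pm X_l+2\pi\Z$ for some $l\ge k_0$. The points $x\pm qh$ are then within $4\delta_l$ of the same point. If this point is not $X_k$, they lie outside $[X_k-4\delta_k,X_k+4\delta_k]$. If it is $X_k$ and $|x-X_k|\ge\frac32\delta_k$, their distance from $X_k$ is at least $\frac54\delta_k$.

\emph{Step 2: evolution of one beam.} Let $J=J_k+j$ be an integer with $|j|\le k^5$. Condition (a) of Lemma~\ref{lem:beam} holds with
\[
W=c_0+c_2s^2-\frac{2\beta J^2}{\pi M^2}\Big(h_k-\frac{\pi\kappa Ms}J\Big)=\eta_kK_kz^2-\dot\mu j(z+\alpha)+O_*(\Lambda^{-k})
\]
on $|z|\le2\delta_k$, where only these values of $z$ matter. We apply the lemma to
\[
a:=e^{ij\alpha(\mu(t)-\mu_-)}\chi(3z/\delta_k)\,u_j.
\]
By \eqref{eq:osc}, \eqref{eq:switch} and Lemma~\ref{lem:gauss}(iii), the integral of the residual is $O(k^{-10})$. Introduce
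\[
F_j^\pm:=\mc S\mc P\Big(e^{iJy+i\mu_\pm J_kz+ijz/d}\,\gamma_{\sigma_k^\pm}(z)\Big).
\]
We use Lemma~\ref{lem:gauss}(i) and (ii) and the identity $\mu_\pm Js=\mu_\pm(J_k+j)(z+\alpha)$. Up to errors $O(k^{-6})$ in $L^2(Q)$, the functions $F^\mp$ of Lemma~\ref{lem:beam} are then, respectively,
\[
e^{i\mu_-J_k\alpha}e^{ij\mu_-\alpha}F_j^-\qquad\text{and}\qquad\epsilon_ke^{i\mu_+J_k\alpha}e^{ij(2\mu_+-\mu_-)\alpha}F_j^+.
\]
By \eqref{eq:alpha} there is $\vartheta_k'\in\R$, independent of $j$, such that
\begin{equation}\label{eq:onebeam}
\big\|V\big(e^{-ijZ_k^-/d}F_j^-\big)-e^{i\vartheta_k'}e^{-ijZ_k^+/d}F_j^+\big\|\le Ck^{-6}.
\end{equation}

\emph{Step 3: superposition.} In the variables $(z,y)$ we have $x-q'y=z+X_k+dy$. The phase of the packet $g_k^\pm$ is $J_ky+\mu_\pm J_k(z+X_k)$. The lattice $2\pi\Z^2$ is generated by $(2\pi,0)$ and $(2\pi q,2\pi)$, and the second translation leaves $z$ fixed. Poisson summation along it gives
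\[
g_k^\pm=e^{i\mu_\pm J_kX_k}\sum_{j\in\Z-J_k}\hat c_j\,e^{ij(X_k-Z_k^\pm)/d}F_j^\pm,\qquad\hat c_j:=\frac1{2\pi}\int_\R e^{-ijy}\gamma_{\sigma_k'}(dy)\d y.
\]
The coefficients $\hat c_j$ are the same for both signs, and $0<\hat c_j\le Ck^{-2}e^{-cj^2k^{-8}}$. Thus $\sum_j\hat c_j\le Ck^2$. Since $\|F_j^\pm\|\le C$, the terms with $|j|>k^5$ contribute $O(e^{-ck^2})$. Summing \eqref{eq:onebeam} over the remaining terms completes the proof.
\end{proof}

\section{Application to Fermi acceleration}\label{sec:fermi}

We now assemble four stages into one period.

\begin{proof}[Proof of Theorem~\ref{teo:main}]
\emph{Step 1: the motion of the flat wall.} Let $\beta_0:=b_0^{-2}$, let $q_1$ be a large even integer, and let $q_2:=q_1+2$. Along the four stages, $\beta$ passes through the values
\[
\beta_0\ \longrightarrow\ \frac{q_2}{q_1}\beta_0\ \longrightarrow\ \beta_0\ \longrightarrow\ \frac{q_1}{q_2}\beta_0\ \longrightarrow\ \beta_0.
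\]
Each stage consists of a smooth transition of unit length and fixed profile, preceded and followed by intervals on which $\beta$ is constant. Then $\|b-b_0\|_{C^r}=O(1/q_1)$, and we fix $q_1$ so that $\pi\|b-b_0\|_{C^r}\le\varepsilon/2$.

We choose the lengths of the constant intervals so that the first stage is resonant of slope $q_1$, the third is resonant of slope $q_2$, and the other two are revival stages. For \eqref{eq:res} it suffices to adjust one length. For a revival stage, changing the two lengths by $\tau_\pm$ changes the pair $(t_+-t_-,\int\beta)$ by
\[
\tau_-(1,\beta(t_-))+\tau_+(1,\beta(t_+)).
\]
For $\tau_\pm>0$ these vectors fill an open cone. The cone contains arbitrarily large discs, so the pair can be brought into $2\pi\Z^2$. We let $T$ be the total length.

\emph{Step 2: the cycle.} Set
\[
\Lambda_1:=\frac{1+\beta_0q_1^2}{1+\beta_0q_1q_2},\qquad\Lambda_2:=\frac{1+\beta_0q_2^2}{1+\beta_0q_1q_2},\qquad\Lambda:=\Lambda_1\Lambda_2=1+\frac{\beta_0(q_2-q_1)^2}{(1+\beta_0q_1q_2)^2}>1.
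\]
With $\sigma_k:=k^{-4}$, we define two admissible sequences of packets:
\[
\begin{array}{c|ccc}
&\text{momentum}&\text{centres}&\text{widths}\\ \hline
g_k&\Lambda^k(\beta_0q_1,1)&(X_k,X_k)&(\sigma_k,\sigma_k)\\
\tilde g_k&\Lambda^k\Lambda_1(\beta_0q_2,1)&(X_k,X_{k+1})&(\sigma_{k+1},\sigma_k)
\end{array}
\]
Recall that $J(\mu,1/M)=(J/M)(q\beta,1)$.

On the first stage we apply Proposition~\ref{prop:transport} with $q=q_1$ and $J_k=\Lambda^k(1+\beta_0q_1^2)$. It gives a wall which carries $g_k$ to $\tilde g_k$. On the third stage we apply it with $q=q_2$ and $J_k=\Lambda^{k-1}\Lambda_1(1+\beta_0q_2^2)$. It gives a wall which carries $\tilde g_{k-1}$ to $g_k$. In both cases the conclusion holds up to a phase and an error $O(k^{-4})$. By Proposition~\ref{prop:revival}, the second and the fourth stage preserve these packets up to a phase and an exponentially small error.

We put $h=0$ on the revival stages and extend $b$ and $h$ periodically. Then $f=b(\pi+h)$ is smooth and $f(0,\cdot)=\pi b_0$. Taking $h$ small enough, we have $\|f-\pi b_0\|_{C^r}\le\varepsilon$.

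At the times $t\in T\Z$ the transformation \eqref{eq:lens} is a fixed dilation, which we use to identify $L^2(\Omega_0)$ with $L^2(Q)$. After multiplying each $g_k$ by a suitable phase, we have proved that
\begin{equation}\label{eq:cycle}
\|Ug_k-g_{k+1}\|\le Ck^{-4}\qquad\text{for all large }k.
\end{equation}

\emph{Step 3: the spectrum.} Since $U$ is unitary, \eqref{eq:cycle} shows that $U^{-k}g_k$ is a Cauchy sequence. By Lemma~\ref{lem:packet},
\[
\psi_*:=\sqrt2\lim_{k\to\infty}U^{-k}g_k
\]
is a unit vector. For $l\ne0$ and large $k$, the discs of indices associated with $g_k$ and $g_{k+l}$ in Lemma~\ref{lem:packet} are disjoint. Hence
\[
\langle U^l\psi_*,\psi_*\rangle=2\lim_{k\to\infty}\langle U^{-k}g_{k+l},U^{-k}g_k\rangle=2\lim_{k\to\infty}\langle g_{k+l},g_k\rangle=0.
\]
The spectral measure of $\psi_*$ is therefore the normalized Lebesgue measure on the circle. This proves (i).

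\emph{Step 4: the energy.} Let $\psi_0\in H^1_0(\Omega_0)$ satisfy $\langle\psi_0,U^l\psi_*\rangle\ne0$ for some $l\in\Z$. Then
\[
\langle U^k\psi_0,g_{k+l}\rangle=\langle\psi_0,U^lU^{-(k+l)}g_{k+l}\rangle\ \longrightarrow\ 2^{-1/2}\langle\psi_0,U^l\psi_*\rangle\ne0.
\]
On the other hand, Lemma~\ref{lem:packet} and the Poincar\'e inequality give
\[
|\langle U^k\psi_0,g_{k+l}\rangle|\le\|U^k\psi_0\|_{H^1_0}\|g_{k+l}\|_{H^{-1}}\le C\Lambda^{-k}\mc E(kT)^{1/2}.
\]
Thus $\mc E(kT)\ge c\Lambda^{2k}$ for large $k$. By Proposition~\ref{prop:wp} and the Poincar\'e inequality, the energy changes at most by a fixed factor within one period. We obtain (ii) with $\lambda:=2T^{-1}\log\Lambda$.
\end{proof}

The proof uses the exact revivals of the rectangle, and its wall is of class $C^\infty$ but not analytic. We do not know whether the same conclusion holds for a bounded planar domain without corners, for an analytic motion, or for a generic one.

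\end{document}
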